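\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\def\P{{\bf P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\O{{\mathcal O}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\Gh{\widehat{G}}
\DeclareMathOperator{\td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Riemann-Roch for Artin stacks]
{Riemann-Roch for Chow groups of arbitrary Artin stacks}
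\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper establishes a Riemann-Roch isomorphism for every
quasi-separated algebraic stack $X$ of finite type over a field. It has
the form
$$
\tau: G(X) \rightarrow \Gh(X) \stackrel{\simeq}{\rightarrow}
\prod_{i \leq \dim X} A_i(X).
$$
Here $G(X)$ is the Grothendieck group of coherent sheaves and the
$A_i(X)$ are the Chow groups of Kresch \cite{Kresch}, all with rational
coefficients. The completion is taken along a filtration $F_dG(X)$
defined in terms of $K$-theory alone. In fact $\tau$ is an isomorphism
at each finite level (Theorem \ref{t.main}):
$$
G(X)/F_{d-1}G(X) \simeq \bigoplus_{i \geq d} A_i(X).
$$

Edidin and Graham \cite[Theorem 4.1]{EG} proved the first isomorphism
when $X$ is the quotient of a separated algebraic space by a linear
algebraic group. For such $X$, our completion is their completion along
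the augmentation ideal, and $\tau$ is their map (Proposition
\ref{p.quotient}). In Theorem \ref{t.main} the stack need not be a
quotient, its singularities and the ground field are arbitrary, and its
stabilizers need not be affine. As an application, Kresch's rational
Chow groups of any smooth stack form a ring, and the Chern character
identifies their product with the completed Grothendieck ring (Corollary
\ref{c.smooth}).

The map $\tau$ is covariant for projective morphisms, and for all proper
representable morphisms if the stabilizers are affine. Both this
distinction and the change of completion are necessary. Section
\ref{s.example} exhibits a smooth stack for which completion along the
augmentation ideal gives the wrong answer, and a smooth proper
representable morphism to it for which $\tau$ cannot be covariant.

For quotients by linear groups, the theorem of \cite{EG} has been
extended to higher $K$-theory by Krishna \cite{Krishna} and by Khan and
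Ravi \cite{KR}, and Krishna and Nath \cite{KN} have proved the
accompanying completion theorem. To\"en \cite{Toen} treated
Deligne-Mumford stacks. The closest result for general stacks is due to
Khan \cite{Khan}. He constructs a Riemann-Roch map to motivic
Borel-Moore homology, which becomes an isomorphism when $G$-theory is
replaced by its \'etale localization. He also identifies the target with
Kresch's groups when the stabilizers are affine and the field is perfect,
so in that case his map offers another approach to Theorem \ref{t.main}.
For general stabilizers it does not (Remark \ref{r.motivic}), and we make
no use of motivic methods. Unlike these authors, we treat only the
Grothendieck group and not the higher $K$-groups.

The main tool is an Adams operation on $\Gh(X)$. For schemes, Soul\'e
\cite{Soule} defined such operations by embedding in a smooth scheme. No
embedding is available here. Instead we specialize the cyclic power of a
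sheaf to the tangent stack, show that its Hilbert series is rational
modulo each $F_d$, and evaluate the series. The description of Adams
operations by cyclic powers is Atiyah's \cite{Atiyah}. Nori \cite{Nori}
combined it with a fixed point formula to prove Riemann-Roch (see
\cite{Pappas} for singular schemes), and the use of the normal cone to
compute fixed point terms goes back to \cite{BFQ}. Boisvert
\cite{Boisvert}, following Rost, used a similar deformation to construct
Steenrod operations. Our filtration is modeled on Kresch's definition of
Chow groups; a related filtration for Deligne-Mumford stacks appears in
\cite[Appendix A]{YZ}.

\subsection{Contents}
Section 2 introduces the filtration, maps the Chow groups onto its graded
pieces, and sets up the induction used in all later proofs. Section 3
constructs the Adams operation. The Riemann-Roch theorem is proved in
Section 4. Section 5 deals with quotient stacks, stacks with affine
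stabilizers and smooth stacks, and Section 6 contains the example.

\subsection{Conventions and notation}
The ground field $k$ is arbitrary.

\medskip

{\bf Stacks.} A stack is a quasi-separated algebraic stack of finite type
over $k$. Its dimension may be negative. A morphism to $X$ is projective
if it factors through a closed embedding in $\P(\E)$ for a coherent sheaf
$\E$ on $X$. We write $W_S = W \times_X S$. Coherent sheaves extend from
an open substack $U$ to $X$. If $U$ is dense, a vector bundle on $U$
extends to a vector bundle on a stack $X'$ which is projective over $X$
and in which $X'_U = U$ is dense: extend it as a coherent sheaf and take
the closure of $U$ in the Grassmannian \cite[Section 2.3]{Kresch}.

\medskip

{\bf Grothendieck groups.} We use the standard formalism of $G$-theory
\cite[Section 3]{KhanK}: the equality $G(X) = G(X_{\rm red})$, proper
representable push-forward, pullback for morphisms of finite
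Tor-dimension, the action of perfect complexes, flat base change, the
projection formula and Quillen's localization sequence. For a line bundle
$L$ put $c(L) = 1 - [L^{-1}]$.

A function $u$ on $X$ with zero locus $X_0$ defines a map
$$
i_u^!: G(X) \rightarrow G(X_0), \qquad
i_u^![\F] = [\F/u\F] - [\ker(u:\F \rightarrow \F)].
$$
It kills classes coming from $X_0$, and it commutes with push-forward,
flat pullback, the action of perfect complexes and any other $i_v^!$. On
$X \times \A^1$ the map $i^!_{u-a}$ is independent of $a \in k$, since it
can be computed by extending to $X \times \P^1$, multiplying by
$c(\O(1))$ and projecting to $X$.

It follows that if $\pi: E \rightarrow X$ is a vector bundle, or a vector
bundle stack \cite{BF}, with zero section $s$, then $\pi^*$ is bijective
with inverse $s^*$. Indeed, scalar multiplication
$m: E \times \A^1 \rightarrow E$ has finite Tor-dimension, and
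$x = i^!_{u-1}m^*x = i^!_u m^*x = \pi^*s^*x$.

\medskip

{\bf Chow groups.} The group $A_d(X)$ is generated by classes
$p_*(\pi^*)^{-1}[V]$, where $p: Y \rightarrow X$ is projective,
$\pi: E \rightarrow Y$ is a vector bundle of rank $r$, and $V \subset E$
is an integral closed substack of dimension $d+r$. The relations come from
rational equivalence on $E$, pullback along surjections of bundles, and
projective push-forward in $Y$ \cite[Section 2.1]{Kresch}. By
\cite[Theorem 2.1.12]{Kresch}, these groups vanish for $d > \dim X$ and
have projective push-forward, flat pullback, a right exact excision
sequence, homotopy invariance for vector bundles, and Chern classes
satisfying the usual identities. They are the usual Chow groups for
algebraic spaces, and the equivariant Chow groups for quotients by linear
groups. Kresch assumes that diagonals are separated, but these results do
not require it \cite[Remark 2.6]{CI}.

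\section{Completions} \label{s.completions}

\subsection{The dimension filtration}
\begin{defn}
Let $F_dG(X) \subset G(X)$ be the span of the classes
\begin{equation} \label{e.gen}
p_*\bigl(c(L_1) \cdots c(L_s)\, y\bigr),
\end{equation}
where $p: Y \rightarrow X$ is projective, $s \geq 0$, the $L_i$ are line
bundles on $Y$, $y \in G(Y)$ and $\dim Y \leq d+s$. Put
$$
\gr_dG(X) = F_dG(X)/F_{d-1}G(X), \qquad
\Gh(X) = \varprojlim_d\, G(X)/F_dG(X).
$$
\end{defn}

We have $F_dG(X) = G(X)$ for $d \geq \dim X$. In \eqref{e.gen} it is
enough to take $Y$ integral, so $F_dG(X)$ is spanned by the images of the
corresponding groups of the reduced irreducible components of $X$. A
congruence modulo $F_d$ in $\Gh(X)$ means an equality in $G(X)/F_dG(X)$.

Suppose that the support of a coherent sheaf $\F$ has dimension at most
$d$, and that $V \subset X$ is integral and closed of dimension $d$. The
{\it multiplicity} $m_V(\F)$ is the length of the pullback of $\F$ to a
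smooth chart, at a generic point of the preimage of $V$.

\begin{lemma} \label{l.basic}
(a) Projective push-forward and the action of perfect complexes preserve
$F_d$. Smooth pullback of relative dimension $r$ maps $F_d$ to $F_{d+r}$.

(b) A virtual vector bundle of rank $0$ maps $F_d$ to $F_{d-1}$. If $Q$
is a vector bundle of rank $r$, then $\lambda_{-1}(Q^\vee)$ maps $F_d$ to
$F_{d-r}$.

(c) If $U \subset X$ is open, $F_dG(X) \rightarrow F_dG(U)$ is onto.

(d) If $\pi: E \rightarrow X$ is a vector bundle of rank $r$, then
$\pi^*F_dG(X) = F_{d+r}G(E)$.

(e) If the support of $\F$ has dimension at most $d$, then
$[\F] \equiv \sum_V m_V(\F)[\O_V]$ modulo $F_{d-1}$.
\end{lemma}

\begin{proof}
Part (a) follows from the projection formula and flat base change.

For (b), let $q$ be a tower of projective bundles, of relative dimension
$m$, on which the given bundles are filtered by line bundles. On a
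$\P^j$-bundle the class $c(\O(1))^j$ pushes forward to $1$. Hence there is
a product $\gamma$ of $m$ classes $c(L)$ with $q_*(\gamma\, q^*x) = x$ for
all $x$. After pullback by $q$, a virtual bundle of rank $0$ is a linear
combination of classes $c(L)$, and $\lambda_{-1}(Q^\vee)$ is a product of
$r$ such classes. Each $c(L)$ lowers the filtration by one, so (b)
follows from (a).

For (c), take a generator \eqref{e.gen} on $U$ with $Y$ integral. Embed
$Y$ as a dense open substack of a stack projective over $X$, and modify
the boundary so that the $L_i$ extend. The class $y$ extends as well.

For (d), let $q: \overline{E} \rightarrow X$ be the projective completion
of $E$. The zero section $s$ is cut out by a regular section of the
universal quotient bundle $Q$, so
$s^*(x|_E) = q_*(\lambda_{-1}(Q^\vee)x)$ for $x \in G(\overline{E})$. By
(a), (b) and (c), $s^*F_{d+r}G(E) \subset F_dG(X)$.

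For (e), by d\'evissage we may assume that $X$ is integral of dimension
$d$. Let $m$ be the generic rank of $\F$. Choose a projective birational
morphism $p: X' \rightarrow X$ and a vector bundle $Q$ on $X'$ which
agrees with $\F$ on a dense open substack. Then
$[\F] - m[\O_X] - p_*(([Q]-m)[\O_{X'}])$ comes from a closed substack of
smaller dimension. Now apply (b).
\end{proof}

\begin{lemma} \label{l.blowup}
Let $p: X' \rightarrow X$ be projective, and an isomorphism outside a
closed substack $Z \subset X$. Put $Z' = X'_Z$. For every $d$ the
push-forward maps give an exact sequence
$$
G(Z')/F_d \rightarrow G(X')/F_d \oplus G(Z)/F_d \rightarrow G(X)/F_d
\rightarrow 0.
$$
\end{lemma}

\begin{proof}
Put $U = X - Z$. Comparing the localization sequences of $(X',Z')$ and
$(X,Z)$, which share the terms $G_1(U)_\Q$ and $G(U)$, gives exactness
before dividing by $F_d$. It remains to show that
$F_dG(X') \oplus F_dG(Z) \rightarrow F_dG(X)$ is onto. Given a generator
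\eqref{e.gen}, let $Y'$ be the closure of $Y_U$ in $Y \times_X X'$. Then
$y$ is a sum of push-forwards from $Y'$ and $Y_Z$. Both have dimension at
most $\dim Y$, so the projection formula gives the claim.
\end{proof}

\subsection{Plain stacks}
The method of \cite{EG} is to pass to a vector bundle on which the
generic stabilizer is trivial. This is impossible when the stabilizer is
not affine, but the following weaker condition can always be achieved.

A group scheme of finite type over a field is {\it anti-affine} if all
its regular functions are constant. Every group scheme $\Gamma$ of finite
type over a field has an anti-affine normal subgroup $\Gamma_{\rm ant}$
with affine quotient \cite[Theorem 1]{Brion}.

\begin{defn}
A stack is {\it plain} if it is integral and the stabilizer of its
geometric generic point is anti-affine.
\end{defn}

An integral stack $X$ has a dense open substack which is a gerbe over an
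integral scheme $B$ \cite[Tag 06RC]{Stacks}. Let $K = k(B)$ be the field
of rational functions on $X$, and let $X_\eta \rightarrow \Spec K$ be the
generic fiber of the gerbe. For $W \rightarrow X$ write $W_\eta$ for the
base change to $X_\eta$. Coherent sheaves on $W_\eta$ and their morphisms
spread out over an open subset of $B$. Hence a class in $G(W)$ which
vanishes on $W_\eta$ comes from $W_Z$ for some closed $Z \subsetneq X$.

\begin{lemma} \label{l.plain}
Let $X$ be plain of dimension $n$.

(a) For a $K$-scheme $T$, pullback is an equivalence between
quasi-coherent sheaves on $T$ and on $T \times_K X_\eta$. Every stack
projective over $X_\eta$ has the form $Y_0 \times_K X_\eta$ with $Y_0$ a
projective $K$-scheme.

(b) If $d < n$, every element of $F_dG(X)$ comes from $F_dG(Z)$ for some
closed $Z \subsetneq X$.

(c) If $d < n$, every element of $A_d(X)$ comes from $A_d(Z)$ for some
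closed $Z \subsetneq X$. The group $A_n(X)$ is spanned by $[X]$.
\end{lemma}

\begin{proof}
The equivalence in (a) can be checked after extending $K$. Then
$X_\eta = B\Gamma$, and sheaves on $T \times B\Gamma$ are sheaves on $T$
with a coaction of $\O(\Gamma) = K$. The second assertion follows by
applying the equivalence to a homogeneous coordinate algebra.

For (b), take a generator \eqref{e.gen} with $Y$ integral, and use
induction on $s$. We may assume that $Y$ dominates $X$. Then
$\dim Y \geq n > d$, so $s \geq 1$. By (a), $L_s$ is trivial on a dense
open substack of $Y$. Thus $c(L_s)y$ comes from a closed substack of
dimension at most $d+s-1$, and the inductive hypothesis applies.

For (c), take a generator $\alpha$ given by $V \subset E \rightarrow Y
\rightarrow X$. By (a), after shrinking $B$ these data are pulled back
from $B$. So the restriction of $\alpha$ to the gerbe over $B$ is the
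flat pullback of a cycle on $B$. After shrinking $B$ again, this cycle is
zero if $d<n$ and a multiple of $[B]$ if $d=n$. Now use excision.
\end{proof}

Integral algebraic spaces are plain. By Lemma \ref{l.plain}(b) and
Noetherian induction, on an algebraic space $F_d$ is therefore spanned by
the sheaves with support of dimension at most $d$. Pulling back to a
smooth chart and using Lemma \ref{l.basic}(e), we find for any stack with
$\dim X \leq n$ that
\begin{equation} \label{e.mult}
F_{n-1}G(X) = \{x : m_V(x) = 0 \mbox{ for all $V$ of dimension $n$}\}.
\end{equation}

\begin{lemma} \label{l.cover}
Let $X$ be reduced. There is a projective morphism
$\coprod X_i \rightarrow X$, an isomorphism outside a closed substack $Z$
with $\dim Z < \dim X$, such that each $X_i$ is normal, is birational to
an irreducible component of $X$, and carries a vector bundle whose total
space is plain.
\end{lemma}

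\begin{proof}
We may assume that $X$ is integral. For some finite extension $K'/K$, the
base change of $X_\eta$ is $B\Gamma$ for a group scheme $\Gamma$ over
$K'$. Let $q: B\Gamma \rightarrow X_\eta$ be the projection, and let $Q'$
be a representation of $\Gamma$ with kernel $\Gamma_{\rm ant}$. Put
$Q = q_*Q'$. The map $q^*Q \rightarrow Q'$ is onto and $\Gamma_{\rm ant}$
acts trivially on every representation, so $q^*Q$ also has kernel
$\Gamma_{\rm ant}$.

Spread out $Q$, extend it to a vector bundle on a stack projective and
birational over $X$, and normalize. If $r$ is the rank of $Q$, the
generic point of $Q^{\oplus r}$ is a frame of $Q$. Its geometric
stabilizer is therefore a base change of $\Gamma_{\rm ant}$.
\end{proof}

\begin{remark}[Reduction to the plain case] \label{r.reduce}
For any $W \rightarrow X$, localization shows that
$\bigoplus G(W_{X_i}) \oplus G(W_Z) \rightarrow G(W)$ is onto. Now
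consider an assertion, modulo $F_dG(X)$, about classes $w \in G(W)$,
where $W \rightarrow X$ runs over a collection of morphisms stable under
base change. Suppose that the assertion is linear in $w$, holds when
$\dim X \leq d$, is preserved by projective push-forward in $X$, and can
be checked after pullback to a vector bundle of rank $r$ over $X$, with
$d$ replaced by $d+r$. This last operation does not change $\dim X - d$.
So in a proof by induction on $\dim X - d$, we may assume that $X$ is
plain and that the assertion holds for all members of the collection over
closed substacks $Z \subsetneq X$.
\end{remark}

\subsection{The class of a cycle}
Let $V$ be integral, let $f \in k(V)^*$, and let $J \subset \O_V$ be the
ideal of denominators of $f$. The formula
\begin{equation} \label{e.boundary}
\partial f = [\O_V/fJ] - [\O_V/J]
\end{equation}
defines a class on any sufficiently large closed $Z \subsetneq V$. Its
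multiplicities in codimension one are the coefficients of $\dv f$, and
its image in $G(V)$ is zero because $J \simeq fJ$.

\begin{prop} \label{p.phi}
There are surjections $\phi: A_d(X) \rightarrow \gr_dG(X)$ with
$\phi[V] = [\O_V]$. They commute with projective push-forward and smooth
pullback, and $\phi(c_1(L) \cap \alpha) = c(L)\phi(\alpha)$.
\end{prop}

\begin{proof}
Define $\phi$ on cycles by $[V] \mapsto [\O_V]$. By Lemma
\ref{l.basic}(e) and \eqref{e.boundary}, it respects rational equivalence
and commutes with smooth pullback. It also commutes with a projective
push-forward $p_*$. Indeed, if $\dim p(V) < d$ then
$p_*[\O_V] \in F_{d-1}$. Otherwise $V \rightarrow p(V)$ is generically
finite, and its degree is the multiplicity of $p_*[\O_V]$.

Using Lemma \ref{l.basic}(d), send a general generator
$p_*(\pi^*)^{-1}[V]$ to $p_*(\pi^*)^{-1}[\O_V]$. The preceding paragraph
shows that this respects the three kinds of relations, and that the
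resulting map commutes with push-forward and pullback.

For a line bundle $\pi: L \rightarrow X$ with zero section $s$, the
operator $(\pi^*)^{-1}s_*$ is $c_1(L)$ on Chow groups and $c(L)$ on
$G(X)$. This gives the last formula. Surjectivity now follows by applying
Lemma \ref{l.basic}(e) to the class $y$ in \eqref{e.gen}.
\end{proof}

\section{Construction of an Adams operation} \label{s.adams}
Let $\ell = 2$, unless $k$ has characteristic $2$, in which case let
$\ell = 3$. Fix a primitive $\ell$-th root of unity $\zeta \in \C$.

If $\E$ is a perfect complex, cyclic permutation splits
$\E^{\otimes \ell}$ into an invariant part $\E_0$ and a complement $\E'$.
Put $\psi^\ell(\E) = [\E_0] - [\E']/(\ell-1)$. For a line bundle this is
$[L^{\ell}]$. For a vector bundle $Q$ put
$$
\theta_t(Q) = \prod_{j=1}^{\ell-1} \sum_i (-\zeta^jt)^i[\wedge^iQ],
\qquad \theta(Q) = \theta_1(Q).
$$
The class $\theta(Q)$ is an integral polynomial in the exterior powers of
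$Q$. It is multiplicative in $Q$, and
$\theta(L) = 1 + [L] + \cdots + [L^{\ell-1}]$.

\begin{thm} \label{t.adams}
There are linear maps $\psi: G(X) \rightarrow \Gh(X)$, defined for all
stacks $X$, with the following properties.

(a) $\psi$ commutes with projective push-forward.

(b) $\psi([\E]x) = \psi^\ell(\E)\psi(x)$ for every perfect complex $\E$.

(c) If $f$ is smooth and representable, then
$\theta(\Omega_f)\psi(f^*x) = f^*\psi(x)$.

(d) If $x \in F_dG(X)$, then $\psi(x) \equiv \ell^{-d}x$ modulo
$F_{d-1}$.
\end{thm}

The proof takes up the rest of this section. Until its final step we
assume that $k$ is algebraically closed, and we extend the coefficients
of $G(X)$ and $\Gh(X)$ to $\Q(\zeta)$.

\subsection{Euler characteristics on cones}
An {\it abelian cone stack} over $X$ \cite[Section 1]{BF} is a stack with
a vertex and a scalar multiplication which, smooth-locally on $X$, has
the form $[C'/E]$. Here $C' = \Spec\Sym {\mathcal N}$ with ${\mathcal N}$
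coherent, and $E$ is a vector bundle acting through a linear map
$E \rightarrow C'$. If $X$ is reduced, it is a vector bundle stack over a
dense open substack. The kernel of a linear map given locally by a map of
presentations $[C'/E] \rightarrow [C''/E'']$ is again an abelian cone
stack, with presentation $[(C' \times_{C''} E'')/E]$.

Put $\mu = \mu_\ell$ and $H = \mu \times \bG_m$. A {\it $\mu$-cone} is a
product of abelian cone stacks
$$
\pi: C = C_1 \times_X \cdots \times_X C_{\ell-1} \rightarrow X,
$$
with $(a,b) \in H$ acting on $C_j$ by the scalar $a^jb$. Let $\xi$ and
$t$ be the characters of $\mu$ and $\bG_m$ such that linear functions on
$C_j$ have weight $\xi^jt$.

For a stack $W$ with a $\mu$-action, let $G^\mu(W)$ be the quotient of the
rational Grothendieck group of $[W/\mu]$ by
$1 + \xi + \cdots + \xi^{\ell-1}$. It is a $\Q(\zeta)$-vector space, with
$\zeta$ acting as $\xi$. It is also a natural direct summand of that
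Grothendieck group, so localization sequences remain exact. Define
$G^H(W)$ in the same way. The stack $[W/\mu]$ is the complement of the
zero section in the line bundle $t$ over $[W/H]$, whence
\begin{equation} \label{e.forget}
G^\mu(W) = G^H(W)/(1-t)G^H(W).
\end{equation}

Let $\F$ be an $H$-equivariant coherent sheaf on a $\mu$-cone $C$, and let
$(R^i\pi_*\F)_{j,n}$ be the part of $R^i\pi_*\F$ of weight $\xi^jt^n$.
Put
$$
\chi_t(\F) = \sum_{i,j,n} (-1)^i\zeta^jt^n\,[(R^i\pi_*\F)_{j,n}].
$$

\begin{lemma} \label{l.series}
This formula defines a $\Q(\zeta)[t^{\pm1}]$-linear map
$\chi_t: G^H(C) \rightarrow G(X)((t))$. If $X$ is integral and $C_j$ is a
vector bundle stack of virtual rank $r_j$ for each $j$, then the generic
rank of $\chi_t(\O_C)$ is $\prod_j(1-\zeta^jt)^{-r_j}$.
\end{lemma}

\begin{proof}
Work on an affine chart where $C = [C'/E]$. There $\F$ gives a finitely
generated graded $\O(C')$-module $M$, and $R\pi_*\F$ is computed by the
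normalized cochain complex of $E$. Its term of degree $i$ is
$M \otimes \O(E)_{>0}^{\otimes i}$. If the $t$-weights of $M$ are at least
$n_0$, those of this term are at least $n_0+i$. So each weight space is a
bounded complex of coherent sheaves, and is zero in weights below $n_0$.
This proves the first assertion.

For the second, let $h'$ and $h$ be the Hilbert series of $\O(C')$ and
$\O(E)$, with $\xi = \zeta$. The generic rank of $\chi_t(\O_C)$ is
$h'\sum_i(1-h)^i = h'/h$.
\end{proof}

The map $\chi_t$ has two further properties.

\medskip

(i) It commutes with smooth base change, with projective push-forward in
the base, and with the action of equivariant perfect complexes on $X$. It
is unchanged by push-forward along a closed embedding of $\mu$-cones.

(ii) For a $\mu$-cone over $X \times \A^1$, we have
$\chi_t(i_u^!w) = \chi_t(i^!_{u-1}w)$.

\medskip

\noindent Property (i) follows, one weight at a time, from flat base
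change, the Leray spectral sequence and the projection formula. For (ii),
apply $R\pi_*$ to the complex $u-a: \F \rightarrow \F$. This gives
$\chi_t(i^!_{u-a}w) = i^!_{u-a}\chi_t(w)$, which is independent of $a$.

Put $\Phi(t) = \prod_{j=1}^{\ell-1}(1-\zeta^jt)$, so that
$\Phi(1) = \ell$.

\begin{prop} \label{p.rational}
Let $C$ be a $\mu$-cone over $X$, let $w \in G^H(C)$ and let $d \in \Z$.
For some $m \geq 0$, all but finitely many coefficients of
$\Phi^m\chi_t(w)$ lie in $F_dG(X)$.
\end{prop}

\begin{proof}
By (i) and Lemma \ref{l.basic}(d), Remark \ref{r.reduce} applies. So we
assume that $X$ is plain and that the proposition holds, for this $d$,
for all $\mu$-cones over closed substacks $Z \subsetneq X$.

Let ${\mathcal C} \rightarrow X \times \A^1$ be the kernel of
multiplication by the coordinate $u$ on $C \times \A^1$. It is a
$\mu$-cone. Its fiber at $u=1$ is $X$, and its fiber at $u=0$ is
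$$
C^+ = C \times_X (X \times_C X).
$$
The factor $X \times_C X$ is locally $\ker(E \rightarrow C')$, which is
affine over $X$. Hence $C \rightarrow C^+$ is a closed embedding, and we
may regard $w$ as a class on $C^+$. By (ii), the class
$e = i_u^![\O_{\mathcal C}] \in G^H(C^+)$ satisfies
$\chi_t(e) = [\O_X]$.

Over a dense open $U \subset X$, the cone $C^+$ is a vector bundle stack.
By homotopy invariance over $U \times BH$, the restrictions of $e$ and
$w$ are pulled back from $G(U)[t^{\pm1}]$. Since $X$ is plain, after
shrinking $U$ they have the form $a(t)[\O]$ and $b(t)[\O]$, with $a$ and
$b$ Laurent polynomials over $\Q(\zeta)$. Taking generic ranks in
$\chi_t(e) = [\O_X]$ gives $a(t) = \prod_j(1-\zeta^jt)^{r_j}$ by Lemma
\ref{l.series}. Thus $a(t)$ divides a power of $\Phi$.

The class $a(t)w - b(t)e$ vanishes over $U$, so it comes from a class
$w'$ on $C^+_Z$, where $i: Z \rightarrow X$ is the complement of $U$. Then
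$$
a(t)\chi_t(w) = b(t)[\O_X] + i_*\chi_t(w'),
$$
and the proposition holds for $w'$.
\end{proof}

Modulo $F_d$, the series $\Phi^m\chi_t(w)$ is now a Laurent polynomial
for large $m$. Its value at $t=1$, divided by $\ell^m$, is independent of
$m$. These values are compatible as $d$ varies, and they vanish on
$(1-t)G^H(C)$. By \eqref{e.forget} they define a map
$$
\chi: G^\mu(C) \rightarrow \Gh(X).
$$
It inherits (i) and (ii), because $G^H \rightarrow G^\mu$ is onto.

\subsection{Deformation of the cyclic power}
Suppose that $\mu$ acts on a stack $D$ over $\A^1$, and that we are given
an equivariant isomorphism $D|_{\bG_m} \simeq M \times \bG_m$. The
{\it specialization} $\spe: G^\mu(M) \rightarrow G^\mu(D_0)$ pulls a class
back to $M \times \bG_m$, extends it to $D$, and applies $i_u^!$. It does
not depend on the extension. It commutes with push-forward, flat pullback
and the action of perfect complexes on $D$.

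For a $k$-algebra $A$ and $u \in A$, let $R_u$ be the $A$-algebra with
basis $1, e_1, \ldots, e_{\ell-1}$ and products
$$
e_ie_{\ell-i} = u^2, \qquad e_ie_j = ue_{i+j} \quad (i+j \neq \ell),
$$
with indices read modulo $\ell$. The group $\mu$ acts on it, with $e_j$ of
degree $j$. The rule $e_j \mapsto ve_j$ defines an equivariant
homomorphism $R_{uv} \rightarrow R_u$, which is an isomorphism if $v$ is a
unit. We have $R_1 \simeq A^\ell$, with $\mu$ permuting the factors
cyclically, while $R_0$ is a trivial square-zero extension of $A$.

Let $D_X \rightarrow \A^1$ be the stack whose points over $(A,u)$ are
$X(R_u)$. This is a Weil restriction along a finite free morphism. For
algebraic spaces it is representable \cite[Tag 05YF]{Stacks}, and it is
affine of finite type if $X$ is. The construction preserves fiber
products, closed embeddings, smooth morphisms and smooth surjections.
Applying it to a presentation shows that $D_X$ is always a stack in our
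sense. (Weil restrictions are used to describe deformation spaces in
\cite{Khan}.)

The homomorphism $R_u \rightarrow R_1$ gives a morphism
$D_X \rightarrow X^\ell$ which identifies $D_X|_{\bG_m}$ with
$X^\ell \times \bG_m$. The fiber at $u=0$ is the $\mu$-cone
$$
N_X = TX \times_X \cdots \times_X TX.
$$
Here $TX$ is the tangent stack. On a smooth chart $U \rightarrow X$ it is
$[TU/T_{U/X}]$, where $TU = \Spec\Sym\Omega_U$. The map
$N_X \rightarrow X^\ell$ is the projection to $X$ followed by the
diagonal. Define
$$
\Lambda_X = \chi \circ \spe: G^\mu(X^\ell) \rightarrow \Gh(X).
$$

Now let $f: Y \rightarrow X$ be projective. Put
$D_{Y/X} = D_Y \times_{D_X} (X \times \A^1)$, using the inclusion
$A \subset R_u$. This deforms the fiber power
$Y^\ell_X = Y \times_X \cdots \times_X Y$ to the $\mu$-cone
$N_{Y/X} = \ker(df: N_Y \rightarrow f^*N_X)$ over $Y$. The next lemma is a
fixed point formula for the action of $\mu$ on $Y^\ell_X$.

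\begin{lemma} \label{l.lefschetz}
Let $C$ be a $\mu$-cone over $X$, and let
$g: Y_X^\ell \times_X C \rightarrow C$ be the projection. For
$w \in G^\mu(Y_X^\ell \times_X C)$ we have
$$
\chi(g_*w) = f_*\chi(\spe w),
$$
where the specialization is taken in $D_{Y/X} \times_X C$.
\end{lemma}

\begin{proof}
We prove the equality modulo $F_d$. Both sides commute with projective
push-forward and smooth pullback in $X$. By Remark \ref{r.reduce} we may
assume that $X$ is plain, and that the congruence holds for classes
supported over a closed $Z \subsetneq X$.

The map $Y \times \A^1 \rightarrow D_{Y/X}$ is a monomorphism. Its source
is proper and its target is separated over $X \times \A^1$, so it is a
closed embedding. Suppose that $w$ comes from a class $w'$ on the diagonal
$Y \times_X C = f^*C$. Then $\spe w$ is the push-forward of $w'$ along
$f^*C \rightarrow N_{Y/X} \times_Y f^*C$. By (i), both sides equal
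$f_*\chi(w')$.

By localization, it remains to show that $G^\mu(W_\eta) = 0$ for
$W = (Y_X^\ell - Y) \times_X C$. Write $Y_\eta = Y_0 \times_K X_\eta$ as in
Lemma \ref{l.plain}(a). Since $\ell$ is prime, $\mu$ acts freely on
$Y_0^\ell - Y_0$. The line bundle $\xi$ on $[W_\eta/\mu]$ is pulled back
from the algebraic space $(Y_0^\ell - Y_0)/\mu$, which has a finite
stratification on whose strata $\xi$ is trivial. So $1-\xi$ acts
nilpotently on $G^\mu(W_\eta)$. It also acts as the nonzero scalar
$1-\zeta$, and therefore this group vanishes.
\end{proof}

\begin{prop} \label{p.covariant}
If $f: Y \rightarrow X$ is projective, then
$\Lambda_X f^\ell_* = f_*\Lambda_Y$.
\end{prop}

\begin{proof}
We use a two-parameter deformation, as in the proof of functoriality of
Gysin maps \cite{KKP}. Let $W \rightarrow \A^2$ be the stack whose points
over $(A,u,v)$ are
$$
Y(R_u) \times_{X(R_u)} X(R_{uv}).
$$
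Put $D' = Y^\ell \times_{X^\ell} D_X$, which deforms $Y^\ell$ to
$M = Y_X^\ell \times_X N_X$. The restrictions of $W$ are as follows.
\begin{enumerate}
\item Over $v \neq 0$ it is $D_Y \times \bG_m$, since $R_{uv} \simeq R_u$.
\item Over $u \neq 0$ it is $\bG_m \times D'$, since $R_u \simeq R_1$ and
$R_{uv} \simeq R_v$.
\item Over $u = 0$ it is the kernel of
$(df,-v): N_Y \times_Y f^*N_X \rightarrow f^*N_X$. This is a $\mu$-cone
over $Y \times \A^1$.
\item Over $v = 0$ it is $D_{Y/X} \times_X N_X$, since
$R_0 \rightarrow R_u$ factors through $A$.
\end{enumerate}
Given $y \in G^\mu(Y^\ell)$, pull it back to
$W|_{uv \neq 0} = Y^\ell \times \bG_m^2$ and extend it to
$w \in G^\mu(W)$. Put $w_0 = i_v^!i_u^!w = i_u^!i_v^!w$.

By (1), the restriction of $i_u^!w$ to $v \neq 0$ is the pullback of
$\spe y \in G^\mu(N_Y)$. By (3) and property (ii),
$\chi(w_0) = \Lambda_Y(y)$.

Let $y' \in G^\mu(M)$ be the specialization of $y$ in $D'$. By (2), the
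restriction of $i_v^!w$ to $u \neq 0$ is the pullback of $y'$ to
$\bG_m \times M$. The identifications of this locus with $\bG_m \times M$
given by (2) and (4) differ by the scalar action of $u$ on $N_X$. This
does not affect the pullback of $y'$, because $y'$ lifts to $G^H(M)$ by
\eqref{e.forget}. Hence $w_0$ is the specialization of $y'$ in the family
(4), and Lemma \ref{l.lefschetz} gives $\chi(g_*y') = f_*\chi(w_0)$.

Finally, $D' \rightarrow D_X$ is projective, so
$g_*y' = \spe(f^\ell_*y)$. Thus
$\Lambda_X(f^\ell_*y) = f_*\chi(w_0) = f_*\Lambda_Y(y)$.
\end{proof}

\subsection{Proof of Theorem \ref{t.adams}}
\mbox{}

{\it Step 1. The definition.} For a coherent sheaf $\F$ put
$\Pow(\F) = [\F^{\boxtimes \ell}] \in G^\mu(X^\ell)$. A direct sum of
sheaves permuted freely by $\mu$ is isomorphic to its twist by $\xi$, so
its class is zero. If $\F$ is an extension of $\F''$ by $\F'$, then
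$\F^{\boxtimes \ell}$ has an equivariant filtration whose quotients are
$(\F')^{\boxtimes \ell}$, $(\F'')^{\boxtimes \ell}$ and sums of this kind.
So $\Pow$ extends to a linear map on $G(X)$. Define
$$
\psi = \Lambda_X \circ \Pow.
$$

\medskip

{\it Step 2. Properties (a) and (b).} For a bounded complex $\F^\bullet$
with coherent cohomology sheaves ${\mathcal H}^i$, we claim that
\begin{equation} \label{e.pow}
[(\F^\bullet)^{\boxtimes \ell}] = \Pow[\F^\bullet].
\end{equation}
In the K\"unneth decomposition of the cohomology, all terms are permuted
freely except the $({\mathcal H}^i)^{\boxtimes \ell}$. Such a term lies in
degree $i\ell$, and the action of a generator of $\mu$ on it is twisted by
the sign $(-1)^{i(\ell-1)}$. It therefore contributes
$(-1)^i\Pow({\mathcal H}^i)$, which proves \eqref{e.pow}.

Taking $\F^\bullet = Rf_*\F$ gives $f^\ell_*\Pow = \Pow f_*$. So (a)
follows from Proposition \ref{p.covariant}.

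Taking $\F^\bullet = \E \otimes \F$ gives
$\Pow([\E]x) = [\E^{\boxtimes \ell}]\Pow(x)$. The pullback of
$\E^{\boxtimes \ell}$ to $D_X$ restricts on $N_X$ to
$\pi^*\E^{\otimes \ell}$, with the permutation action. Setting
$\xi = \zeta$ turns the equivariant class of $\E^{\otimes \ell}$ into
$\psi^\ell(\E)$; for $\ell = 3$, note that a transposition exchanges the
two nontrivial eigenspaces. So (b) follows from (i).

\medskip

{\it Step 3. Property (c).} Let $f: Y \rightarrow X$ be smooth and
representable. Then $D_Y \rightarrow D_X$ is smooth, so
$\spe \circ \Pow$ commutes with pullback. The map
$h = df: N_Y \rightarrow f^*N_X$ is a torsor under the vector bundle
$T_f^{\oplus(\ell-1)}$. Hence $h_*\O$ has an $H$-equivariant filtration by
degree, whose quotients are the symmetric powers of
$\bigoplus_j \Omega_f \otimes \xi^jt$. For an $H$-equivariant coherent
sheaf $\F$ on $f^*N_X$, the weight estimate in Lemma \ref{l.series} shows
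that only finitely many of these quotients contribute to each coefficient
of $\chi_t(h^*\F)$. The generating series of the symmetric powers is
$\theta_t(\Omega_f)^{-1}$, so
$$
\theta_t(\Omega_f)\chi_t(h^*\F) = \chi_t(\F).
$$
Evaluating at $t=1$ and using (i) gives (c).

\medskip

{\it Step 4. Property (d).} By (a) and (b), $\psi$ sends the generator
\eqref{e.gen} to $p_*(c(L_1^\ell) \cdots c(L_s^\ell)\psi(y))$. In
particular $\psi$ preserves the filtration. Since
$c(L^\ell) \equiv \ell c(L)$ modulo $c(L)^2$, Lemma \ref{l.basic}(e)
reduces (d) to the case where $X$ is integral of dimension $d$ and
$x = [\O_X]$.

By \eqref{e.mult} we need only compute the generic rank of $\psi(x)$. By
(c) we may shrink $X$, so we assume that it is smooth. Then $D_X$ is
smooth over $\A^1$, and $\spe\Pow(x) = [\O_{N_X}]$. The stack $TX$ is a
vector bundle stack of virtual rank $d$. By Lemma \ref{l.series} the rank
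of $\psi(x)$ is $\Phi(1)^{-d} = \ell^{-d}$.

\medskip

{\it Step 5. Descent.} Let $k$ be arbitrary, and return to rational
coefficients. The group $G(X_{\bar k})$ is the direct limit of the
$G(X_{k'})$ over finite extensions $k'/k$. The push-forwards to $X$,
divided by $[k':k]$, are compatible with this system. Together with the
normalized trace $\Q(\zeta) \rightarrow \Q$, they give a map
$$
\rho: G(X_{\bar k}) \otimes \Q(\zeta) \rightarrow G(X)
$$
which is left inverse to base change. It preserves $F_d$, since each
generator \eqref{e.gen} is defined over some $k'$ and
$X_{k'} \rightarrow X$ is projective. It commutes with push-forward, flat
pullback and the action of perfect complexes on $X$. Hence
$x \mapsto \rho\psi(x_{\bar k})$ has properties (a)--(d). \qed

\section{The Riemann-Roch isomorphism}

\begin{thm} \label{t.main}
For every quasi-separated algebraic stack $X$ of finite type over a field
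there is a linear map $\tau: G(X) \rightarrow \prod_i A_i(X)$ with the
following properties.

(a) For every $d$, $\tau$ induces an isomorphism
$$
G(X)/F_{d-1}G(X) \stackrel{\simeq}{\rightarrow} \bigoplus_{i \geq d}A_i(X),
$$
whose restriction to $\gr_dG(X)$ is the inverse of $\phi$. In particular,
$\tau$ induces an isomorphism $\Gh(X) \simeq \prod_i A_i(X)$.

(b) $\tau$ is covariant for projective morphisms.

(c) $\tau([Q]x) = \ch(Q) \cap \tau(x)$ for every vector bundle $Q$.

(d) If $f$ is smooth and representable, then
$\tau(f^*x) = \td(T_f) \cap f^*\tau(x)$.
\end{thm}

By Theorem \ref{t.adams}(d), $\psi$ acts on $G(X)/F_{d-1}$, where it
satisfies
$$
\prod_{i=d}^{\dim X}(\psi - \ell^{-i}) = 0.
$$
So it is diagonalizable, and its $\ell^{-i}$-eigenspace maps
isomorphically onto $\gr_iG(X)$. This gives decompositions
\begin{equation} \label{e.split}
G(X)/F_{d-1} \simeq \bigoplus_{i \geq d}\gr_iG(X), \qquad
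\Gh(X) \simeq \prod_i\gr_iG(X),
\end{equation}
compatible with projective push-forward. We first show that $\phi$ is
bijective, and then check the formulas.

\subsection{Injectivity of $\phi$}
We show that $\phi: A_d(X) \rightarrow \gr_dG(X)$ is injective by
induction on $\dim X - d$. If this number is negative, $A_d(X) = 0$. We
may assume that $X$ is reduced, since
$A_d(X_{\rm red}) \rightarrow A_d(X)$ is onto and
$\gr_dG(X_{\rm red}) = \gr_dG(X)$.

\medskip

{\it Step 1. Reduction to a normal plain stack.} Let
$p: X' = \coprod X_i \rightarrow X$ and $Z$ be as in Lemma \ref{l.cover},
and put $Z' = X'_Z$. Consider the commutative diagram
$$
\begin{array}{ccccc}
A_d(Z') & \rightarrow & A_d(X') \oplus A_d(Z) & \rightarrow & A_d(X)\\
\downarrow & & \downarrow & & \downarrow\\
\gr_dG(Z') & \rightarrow & \gr_dG(X') \oplus \gr_dG(Z) & \rightarrow &
\gr_dG(X).
\end{array}
$$
The top row is a complex, and its second map is onto by excision. The
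bottom row is exact, because it is the $\ell^{-d}$-eigenspace of the
sequence of Lemma \ref{l.blowup} for $d-1$. The left vertical map is onto.
So the right vertical map is injective if the middle one is.

The inductive hypothesis applies to $Z$, which leaves the $X_i$. Pullback
to a vector bundle is bijective on Chow groups, commutes with $\phi$, and
preserves $\dim X - d$. We may therefore assume that $X$ is normal and
plain.

\medskip

{\it Step 2. The normal plain case.} Let $n = \dim X$, and let
$\alpha \in A_d(X)$ satisfy $\phi(\alpha) = 0$. If $d = n$, then
$\alpha = 0$ by Lemma \ref{l.plain}(c) and \eqref{e.mult}. So let $d < n$.
Then $\alpha$ comes from a class $\beta \in A_d(Z)$ for some closed
$Z \subsetneq X$. We will enlarge $Z$ several times. By induction $\phi$
is injective on $A_d(Z)$ for every choice.

Lift $\phi(\beta)$ to $b \in F_dG(Z)$. The image of $b$ lies in
$F_{d-1}G(X)$. By Lemma \ref{l.plain}(b), after enlarging $Z$ and changing
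the lift, this image is zero. By Lemma \ref{l.plain}(a), the category of
coherent sheaves on $X$ modulo torsion sheaves is that of finite
dimensional $K$-vector spaces. Quillen's localization sequence therefore
reads
$$
K^* \otimes \Q \stackrel{\partial}{\rightarrow}
\varinjlim_{Z \subsetneq X} G(Z) \rightarrow G(X),
$$
with $\partial$ given by \eqref{e.boundary}. After multiplying by a
positive integer and enlarging $Z$, we have $b = \partial f$ in $G(Z)$ for
some $f \in K^*$.

If $d = n-1$, Lemma \ref{l.basic}(e) gives $\phi(\beta) = \phi(\dv f)$ on
$Z$. So $\beta = \dv f$, and $\alpha = 0$.

If $d < n-1$, then $b \in F_{n-2}G(Z)$, so $\dv f = 0$ as a cycle by
\eqref{e.mult}. Since $X$ is normal, $f$ is a unit. Hence
$b = \partial f = 0$, so $\beta = 0$ and $\alpha = 0$. This completes the
induction.

\subsection{Properties of $\tau$}
Define $\tau$ by composing \eqref{e.split} with $\prod\phi^{-1}$.
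Properties (a) and (b) are now immediate. By construction
$\tau\psi = \Psi\tau$ on $\Gh(X)$, where $\Psi$ multiplies $A_i(X)$ by
$\ell^{-i}$.

For a line bundle $L$, the operator $\log L = \sum_{m \geq 1}c(L)^m/m$ is
defined on $\Gh(X)$. By Theorem \ref{t.adams}(b),
$\psi \circ \log L = \ell \log L \circ \psi$. So $\log L$ maps the
$\ell^{-i}$-eigenspace to the $\ell^{-(i-1)}$-eigenspace. The induced map
$\gr_i \rightarrow \gr_{i-1}$ is $c(L)$. By Proposition \ref{p.phi},
$\tau \circ \log L = c_1(L) \circ \tau$, and exponentiating gives (c) for
$L$. For a general bundle $Q$, write $x = q_*q^*x$, where $q$ is the flag
bundle of $Q$. Then (c) follows from (b) and the projection formula.

For (d), we may assume that $f$ has constant relative dimension $r$. Put
$U = \td(T_f)^{-1}\tau f^*\tau^{-1}$. If $x_1, \ldots, x_r$ are the Chern
roots of $T_f$, then
$$
\Psi \circ \td(T_f)^{-1}
= \prod_j\frac{1-e^{-\ell x_j}}{\ell x_j} \circ \Psi
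= \ell^{-r}\ch(\theta(\Omega_f))\td(T_f)^{-1} \circ \Psi.
$$
With Theorem \ref{t.adams}(c), this gives $\Psi U = \ell^{-r}U\Psi$. So
$U$ maps $A_i$ to $A_{i+r}$. By (a) and Proposition \ref{p.phi}, the
component of $U\alpha$ in $A_{i+r}$ is $f^*\alpha$ for $\alpha \in A_i$.
Since $U$ is continuous, $U = f^*$. This proves Theorem \ref{t.main}. \qed

\section{Special classes of stacks}

\subsection{Quotient stacks}
The following proposition shows that Theorem \ref{t.main} contains
\cite[Theorem 4.1]{EG}.

\begin{prop} \label{p.quotient}
Let $X = [M/G]$, where $M$ is an algebraic space and $G \subset GL_r$ is
a closed subgroup scheme. Let $I \subset R(GL_r)$ be the augmentation
ideal.

(a) The filtration $F_dG(X)$ defines the $I$-adic topology.

(b) If $M$ is separated, $\tau$ is the map $\tau^G$ of \cite{EG}.
\end{prop}

\begin{proof}
(a) By Lemma \ref{l.basic}(b), $I^nG(X) \subset F_{\dim X - n}G(X)$. For
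the converse we pass to a maximal torus, as in \cite{EG}. Write
$X = [M'/GL_r]$, let $T$ be the diagonal torus, and put $X_T = [M'/T]$.
The map $X_T \rightarrow X$ is a tower of affine bundles followed by a
flag bundle. Affine bundles induce isomorphisms on $G$
\cite[Theorem 4.1]{Thomason}, so $G(X) \rightarrow G(X_T)$ has an
$R(GL_r)$-linear left inverse.

Let $L_1, \ldots, L_r$ be the standard characters of $T$. The non-leading
coefficients of $\prod_j(z - c(L_j))$ lie in $I$, so
$c(L_j)^r \in IR(T)$. Given $n$, put $m = rn$ and
$W = M' \times^T (\A^m - 0)^r$. This is an algebraic space. It is the
complement in $\bigoplus_j L_j^{\oplus m}$ of $r$ subbundles with Koszul
classes $c(L_j)^m$. So the kernel of $G(X_T) \rightarrow G(W)$ is
$$
\sum_j c(L_j)^mG(X_T) \subset I^nG(X_T).
$$
Since $F_{-1}G(W) = 0$, the group $F_dG(X)$ maps into this kernel for
$d \ll 0$. Applying the left inverse gives $F_dG(X) \subset I^nG(X)$.

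(b) First let $X$ be a separated algebraic space. By Chow's lemma,
alterations \cite[Theorem 4.1 and Remark 4.2]{deJong} and Noetherian
induction, $G(X)$ is spanned by classes $p_*[\O_Y]$, with $p$ projective
and $Y$ smooth and quasi-projective over a finite extension $k'$ of $k$.
By Theorem \ref{t.main}, $\tau$ sends this class to
$p_*(\td(T_{Y/k'}) \cap [Y])$. So does the classical Riemann-Roch map
(\cite[Theorem 18.3]{Fulton}, \cite{Gillet}), and hence the two agree.

In general, let $U$ be an open set in a representation $V$ of $G$, on
which $G$ acts freely. By definition, in codimensions less than that of
$V-U$, the class $\tau^G(x)$ is obtained by pulling $x$ back to
$M \times^G U$, applying the classical map and dividing by $\td(V)$. By
Theorem \ref{t.main}(d), the same rule computes $\tau(x)$.
\end{proof}

\subsection{Stacks with affine stabilizers}
\begin{prop} \label{p.proper}
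Let $f: Y \rightarrow X$ be proper and representable, and suppose that
$X$ has affine stabilizers. Then $f_*F_dG(Y) \subset F_dG(X)$. The
resulting push-forward $f_* = \phi^{-1}f_*\phi$ on Chow groups extends the
push-forward of cycles, and $\tau f_* = f_*\tau$.
\end{prop}

\begin{proof}
We show by induction on $s$, for all such $f$, that
$f_*(c(L_1) \cdots c(L_s)y) \in F_dG(X)$ whenever $\dim Y \leq d+s$. For
$s=0$ this holds because $\dim f(Y) \leq d$. For $s>0$, the inductive
hypothesis applies whenever $c(L_s)y$ comes from a closed substack of
dimension less than $d+s$.

We may assume that $Y$ is integral and $X = f(Y)$. By the last remark, we
may replace $X$ by the modification of Lemma \ref{l.cover} and $Y$ by its
strict transform. By Lemma \ref{l.basic}(d), we may then assume that $X$
is plain. Its generic stabilizer is both affine and anti-affine, hence
trivial. So $X$ and $Y$ are generically schemes, $L_s$ is generically
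trivial, and the inductive hypothesis applies. This proves the inclusion.
The assertion about cycles is proved as in Proposition \ref{p.phi}.

Besides properness and representability, the proof of Theorem
\ref{t.adams}(a) used two facts about $f$ and its base changes. One is
the inclusion just proved. The other, in Lemma \ref{l.lefschetz}, is that
over a plain base $Y_\eta$ comes from an algebraic space over $K$. This
holds here because $X_\eta = \Spec K$. The base changes of Remark
\ref{r.reduce} are representable, so they keep the stabilizers affine.
Hence $f_*$ commutes with $\psi$, and therefore with $\tau$.
\end{proof}

A proper push-forward on Chow groups in this setting was first
constructed, by other means, in \cite[Appendix B]{BS}.

\subsection{Smooth stacks}
If $X$ is smooth, coherent sheaves are perfect and $G(X)$ is a ring.
Kresch constructs an intersection product on his groups when the
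stabilizers are affine. Rationally, one exists in general.

\begin{cor} \label{c.smooth}
Let $X$ be smooth of pure dimension $n$, and put $A^i(X) = A_{n-i}(X)$.
Then $F_{n-i} \cdot F_{n-j} \subset F_{n-i-j}$, so $\phi$ makes $A^*(X)$ a
graded ring. There is a ring isomorphism
$$
\ch: \Gh(X) \stackrel{\simeq}{\rightarrow} \prod_{i \geq 0}A^i(X)
$$
which sends a vector bundle $Q$ to $\ch(Q) \cap [X]$, and
$\tau(x) = \ch(x) \cdot \tau(\O_X)$.
\end{cor}

\begin{proof}
Each $F_d$ is an ideal by Lemma \ref{l.basic}(a). An element
$x \in F_{n-1}$ has rank $0$ at every point. So for a generator
\eqref{e.gen} with $Y$ integral, $p^*x \cdot y$ has multiplicity $0$ along
$Y$. By \eqref{e.mult}, $F_{n-1} \cdot F_d \subset F_{d-1}$. Hence
$\psi(1)$ and $\epsilon = \tau^{-1}[X]$ are units of $\Gh(X)$.

Put $\psi' = \psi(1)^{-1}\psi$. By Theorem \ref{t.adams}(b),
$\psi(xy) = \psi'(x)\psi(y)$, so $\psi'$ is a ring endomorphism. Define
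$\ch(x) = \tau(x\epsilon)$. This is a filtered isomorphism which induces
$\phi^{-1}$ on graded pieces. Since
$\psi(x\epsilon) = \ell^{-n}\psi'(x)\epsilon$, it carries the
$\ell^i$-eigenspace of $\psi'$ onto $A^i(X)$. The product of the
$\ell^i$- and $\ell^j$-eigenspaces lies in the $\ell^{i+j}$-eigenspace.
This proves the inclusion and shows that $\ch$ is multiplicative. Its
value on $Q$ is given by Theorem \ref{t.main}(c), and
$\tau(x) = \ch(x)\ch(\epsilon^{-1}) = \ch(x)\tau(\O_X)$.
\end{proof}

By Lemma \ref{l.basic}(e), the product of two cycles which meet properly
is given by Serre's Tor formula.

\section{An example} \label{s.example}
Let $k = \C$, let $E$ be an elliptic curve with dual curve $S$, and let
${\mathcal P}$ be the Poincar\'e bundle on $E \times S$. The complement of
the zero section in ${\mathcal P}$ is a commutative group scheme $\Gamma$
over $S$, the universal extension of $E$ by $\bG_m$. Let
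$X = [S/\Gamma]$ be its classifying stack, which is smooth of dimension
$-1$. The inclusion $\bG_m \subset \Gamma$ gives a morphism
$$
f: Y = S \times B\bG_m \rightarrow X.
$$
Its base change to $S$ is $E \times S \rightarrow S$, so $f$ is smooth,
proper and representable.

\begin{prop} \label{p.example}
(a) The ideal $I_X \subset G(X)$ of all classes of rank $0$ has square
zero, but $G(X) \rightarrow \Gh(X)$ is not onto. Hence $\tau$ does not
identify the $I_X$-adic completion of $G(X)$ with $\prod_iA_i(X)$.

(b) There are no maps $f_*: A_i(Y) \rightarrow A_i(X)$ for which
$\tau f_* = f_*\tau$.
\end{prop}

\begin{proof}
For a point $a$ of $S$ we have
$\O(\Gamma_a) = \bigoplus_m H^0(E,{\mathcal P}_a^m)$. So $\Gamma_a$ is
anti-affine unless $a$ is a torsion point. In particular $X$ is plain.
Fix a point $a$ of order $2$. Restriction to $\bG_m$ identifies
$G(B\Gamma_a)$ with $\Q[t^{\pm2}]$.

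A coherent sheaf $\F$ on $X$ is a $\Gamma$-equivariant sheaf on $S$. It
splits into weight spaces $\F_m$ for $\bG_m$. For $m \neq 0$ these vanish
at the generic point, so they have finite length. For $j \geq 1$ define
$\delta_j: G(X) \rightarrow \Q$ by
$$
\delta_j(\F) = \sum_{m \neq 0} m^j \operatorname{length}_a(\F_m).
$$
On the image of $g(t) \in G(B\Gamma_a)$, its value is
$(t\,d/dt)^jg$ at $t=1$.

We claim that $\delta_j$ vanishes on $F_{-3-j}G(X)$. By Lemma
\ref{l.plain}(b), this group is spanned by the images of the
$F_{-3-j}G(B\Gamma_b)$ for closed points $b$, and only $b=a$ matters. The
composite $\P^j \rightarrow B\bG_m \rightarrow B\Gamma_a$ is smooth of
relative dimension $j+2$, and $F_{-1}G(\P^j) = 0$. So every
$g \in F_{-3-j}G(B\Gamma_a)$ is divisible by $(1-t)^{j+1}$. This proves
the claim.

(a) Since $X$ is plain, $I_X$ is spanned by classes from the fibers
$B\Gamma_b$. These are disjoint divisors with trivial normal bundles, so
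$I_X^2 = 0$. By the claim, the $\delta_j$ extend to a map
$\delta: \Gh(X) \rightarrow \prod_{j \geq 1}\Q$. The class $(1-t^2)^j$ on
$B\Gamma_a$ lies in $F_{-2-j}$. It is killed by $\delta_i$ for $i<j$ but
not by $\delta_j$. Hence $\delta$ is onto. On the other hand,
$\delta(G(X))$ lies in the span of the sequences $(m^j)_j$, which is
countable.

(b) For $m \neq 0$, the complex $Rf_*(t^m)$ has weight $m$, and its
pullback to $S$ is the direct image of ${\mathcal P}^{\pm m}$. This is
concentrated in degree $1$, and has length $1$ at each $m$-torsion point
and $0$ elsewhere. So $\delta_1(f_*t^m)$ is $-m$ for even $m$ and $0$ for
odd $m$. For $y = (1-t)^4$ we get
$$
\delta_1(f_*y) = -2\binom{4}{2} - 4\binom{4}{4} = -16,
$$
and therefore $f_*y \notin F_{-4}G(X)$. But $y \in F_{-4}G(Y)$, since
$\dim Y = 0$. By Theorem \ref{t.main}(a), $\tau(y)$ vanishes in dimensions
$\geq -3$, while $\tau(f_*y)$ does not.
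\end{proof}

\begin{remark} \label{r.motivic}
Consider any Riemann-Roch map which agrees with that of \cite{EG} on the
quotient stack $Y$ and is covariant for $f$, as a map to motivic
Borel-Moore homology is. It sends $f_*y$ to zero in dimensions $\geq -3$,
although $f_*y$ is nonzero in $G(X)/F_{-4}G(X)$. So no such map can
satisfy Theorem \ref{t.main}(a).
\end{remark}

\end{document}
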